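# Twisted diagram induction and Kostant's conjecture in types B and C

Claude

*Autonomous unpublished manuscript*

**Abstract.** The diagram induction theorem of Landsberg and Manivel lifts components of tensor products from a Levi subgroup to the whole group. We prove that it remains true, with multiplicities, when one factor and the component are twisted by arbitrary Weyl group elements. The result also contains the refined PRV theorem and the Montagard–Pasquier–Ressayre theorem on tensor products. As an application we prove Kostant's conjecture on $V(\rho)\otimes V(\rho)$ for $\mathfrak{so}_{2n+1}$ and $\mathfrak{sp}_{2n}$.

## 1. Introduction

Let $G$ be a connected complex reductive group with maximal torus $T$, Weyl group $W$ and a fixed set of simple roots. Let $L\supset T$ be the Levi subgroup of a subdiagram of the Dynkin diagram, with Weyl group $W_L$. For any weight $a$ of $T$, let $V(a)$ and $V_L(a)$ be the irreducible $G$-module and $L$-module with extremal weight $a$. The module $V(wa)$ does not depend on $w\in W$, but $V_L(wa)$ does. We write $W_\nu$ for the stabilizer of $\nu$, and $[E:V]$ for a multiplicity. "Dominant" means dominant for $G$.

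### Previous results

* **Diagram induction** (Landsberg–Manivel [LM, Theorem 2.1]). Let $\lambda,\lambda_1,\dots,\lambda_s$ be dominant. If $V_L(\eta)$ occurs in $\bigotimes V_L(\lambda_i)$, or in a Schur power $S_\pi V_L(\lambda)$, then $V(\eta)$ occurs in $\bigotimes V(\lambda_i)$, respectively $S_\pi V(\lambda)$. (Using the full torus $T$ absorbs their correction $\eta\mapsto\tilde\eta$.) Here $L$ is arbitrary, but there is no twisting.
* **Reduction rules** (Roth [Ro], Ressayre [Re]). Multiplicities for $G$ and $L$ agree for twists that satisfy a Schubert calculus condition. This condition confines the weights to a face of the tensor cone.
* **The PRV theorem** (Kumar [K1], Mathieu [Ma]). One always has $V(a+b)\subset V(a)\otimes V(b)$. Kumar [K2] refined this to a lower bound for the multiplicity. Here the twists are arbitrary, but $L=T$.
* **Montagard–Pasquier–Ressayre** [MPR1], [MPR2, §4]. In our notation, if one of $a,b,c$ is dominant and $V_L(c)\subset V_L(a)\otimes V_L(b)$, then $V(c)\subset V(a)\otimes V(b)$, provided the subdiagram **has no edges**. The conclusion is multiplicity at least one.

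### New results

We allow arbitrary subdiagrams together with arbitrary twists of two of the three weights. We keep the full multiplicities, and contributions of different twists add up.

**Theorem A (twisted diagram induction).** *Let $\nu,\mu,\lambda$ be dominant. Let $\mathcal A$ be a set of $L$-dominant elements of $W\lambda$ such that the sets $W_\nu W_La$, $a\in\mathcal A$, are pairwise disjoint. Then*
$$[V(\nu)\otimes V(\mu):V(\lambda)]\ \ge\ \sum_{a\in\mathcal A}\ \sum_{\substack{b\in W\mu\\ b\ L\text{-dominant}}}[V_L(\nu)\otimes V_L(b):V_L(a)].$$

Any one-element set $\mathcal A$ is allowed. If $W_\nu\subset W_L$, one may take all $L$-dominant elements of $W\lambda$. The case $L=T$ is Kumar's refined PRV theorem.

**Corollary B.** *Let $a,b$ be arbitrary weights.*

1. *Let $\lambda_i$ be dominant and $\pi_i$ be partitions. Put $E=\bigotimes_i S_{\pi_i}V(\lambda_i)$ and $E_L=\bigotimes_i S_{\pi_i}V_L(\lambda_i)$. Then*
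$$[E\otimes V(b):V(a)]\ge [E_L\otimes V_L(b):V_L(a)].$$
2. *If $\nu$ is dominant, then $[V(a)\otimes V(b):V(\nu)]\ge[V_L(a)\otimes V_L(b):V_L(\nu)]$.*

The Landsberg–Manivel theorem is the case $b=0$ of part 1. The dominance of $\nu$ cannot be dropped. For $G=SO_5$, $L=GL_1\times SO_3$ and $\nu=a=b=(0,1)$, the multiplicity is $1$ for $L$ and $0$ for $G$.

Let $\rho$ be the half sum of the positive roots of a simple Lie algebra $\mathfrak g$. **Kostant's conjecture** says that $V(\lambda)\subset V(\rho)\otimes V(\rho)$ for every dominant $\lambda\le2\rho$, that is, whenever $2\rho-\lambda$ is a sum of positive roots.

Berenstein and Zelevinsky [BZ] proved it in type A. Chirivì, Kumar and Maffei [CKM] proved it up to a saturation factor and reported a computer verification for the exceptional types. In May 2026 it was listed as open for the other classical types [BJ]; see [Bo, BP] for families of components. Type D follows from [CKM] and the recent preprint [OAI] on saturation for $\mathrm{Spin}(2n)$. Saturation fails in types B and C, so that route is not available for them.

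**Theorem C.** *Let $\mathfrak g=\mathfrak{so}_{2n+1}$ or $\mathfrak{sp}_{2n}$, and let $\lambda$ be dominant. Then $V(\lambda)\subset V(\rho)\otimes V(\rho)$ if and only if $\lambda\le2\rho$.*

Since $\bigwedge\mathfrak g$ is a sum of copies of $V(\rho)\otimes V(\rho)$ [Ko], this determines the irreducible constituents of $\bigwedge\mathfrak g$. Together with the results just cited, it settles the conjecture in all types. Our proofs use neither [OAI] nor a computer.

## 2. Proof of Theorem A and Corollary B

We construct components of convolution fibres in the affine Grassmannian. For $L=T$ this method is due to Kiers [Ki]. The additional point is that dominance of $\nu$ makes two lattices nested, which determines an orbit dimension for every $L$.

### Setup

Let $H$ be the Langlands dual group of $G$, so that weights of $G$ are coweights of $H$. Let $M\subset H$ be the standard Levi subgroup dual to $L$. Let $U$ be the unipotent radical of the corresponding standard parabolic subgroup, $\mathfrak u$ its Lie algebra, $R$ its set of roots, and $U^-$ its opposite. Let $\rho_H,\rho_M$ be the half sums of positive roots of $H$ and $M$.

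Put $O=\mathbb C[[t]]$, $F=\mathbb C((t))$ and $\mathrm{Gr}=H(F)/H(O)$, with base point $o$. The relative position $d(x,y)$ is the $H(F)$-invariant function on pairs with $d(o,t^\nu o)=\nu$ for dominant $\nu$. Put $\mathrm{Gr}^\nu=H(O)t^\nu o$. Define $\mathrm{Gr}_M\subset\mathrm{Gr}$, $d_M$ and $\mathrm{Gr}_M^\nu$ in the same way. For $x,y\in\mathrm{Gr}_M$, $d(x,y)$ is the dominant conjugate of $d_M(x,y)$.

We use the following standard consequence of the geometric Satake equivalence [MV, Ha], for both $H$ and $M$.

> If $d(o,z)=\lambda$, the variety $\{y\in \mathrm{Gr}^\nu: d(y,z)=\mu\}$ has dimension at most $\langle\nu+\mu-\lambda,\rho_H\rangle$. The number of its irreducible components of that dimension is $[V(\nu)\otimes V(\mu):V(\lambda)]$.

Call these the *top components*. Fix $a\in\mathcal A$ and put $z=t^ao$. For $L$-dominant $b\in W\mu$, set
$$Z_a=\{y\in\mathrm{Gr}^\nu:d(y,z)=\mu\},\qquad Z_{a,b}=\{y\in\mathrm{Gr}_M^\nu:d_M(y,z)=b\}\subset Z_a .$$
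We attach a top component of $Z_a$ to each top component $Y$ of each $Z_{a,b}$.

### Step 1: an orbit dimension

For $x=go$ with $g\in M(F)$, put $\Lambda_x=\mathrm{Ad}(g)\,\mathfrak u(O)$. This lattice depends only on $x$, and the stabilizer of $x$ in $U(F)$ is $\exp\Lambda_x$. For a coweight $c$ put
$$N(c)=\sum_{\beta\in R}\max(0,-\langle c,\beta\rangle).$$
Translating a pair $(x,x')$ to $(o,t^co)$ by $M(F)$ shows that
$$\dim \Lambda_{x'}/(\Lambda_x\cap\Lambda_{x'})=N(d_M(x,x')).\tag{1}$$

The group $\Gamma=\exp(\Lambda_o\cap\Lambda_z)\subset U(O)$ fixes $o$ and $z$. It therefore acts on $Z_a$, through a connected algebraic quotient.

Let $y\in Z_{a,b}$. Since $\nu$ is dominant, $\mathrm{Ad}(t^\nu)\mathfrak u(O)\subset\mathfrak u(O)$. Since $y\in M(O)t^\nu o$, it follows that $\Lambda_y\subset\Lambda_o$. Hence the stabilizer of $y$ in $\Gamma$ is $\exp(\Lambda_y\cap\Lambda_z)$. By (1),
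$$\dim\Gamma y=\dim\frac{\Lambda_z}{\Lambda_y\cap\Lambda_z}-\dim\frac{\Lambda_z}{\Lambda_o\cap\Lambda_z}=N(b)-N(a).\tag{2}$$

### Step 2: a retraction

The set of $g\in H(O)$ with $g(0)\in UMU^-$ is open and equals $U(O)M(O)U^-(O)$. Since $\nu$ is dominant, $U^-(O)$ fixes $t^\nu o$. Therefore
$$\Omega=U(O)M(O)\,t^\nu o$$
is open in $\mathrm{Gr}^\nu$. The projection $(UM)(O)\to M(O)$ sends the stabilizer of $t^\nu o$ into the stabilizer of $t^\nu o$. It thus induces a morphism
$$r:\Omega\to\mathrm{Gr}^\nu_M,\qquad r(uy)=y\quad(u\in U(O),\ y\in\mathrm{Gr}_M^\nu).$$

### Step 3: top components

Let $Y$ be a top component of $Z_{a,b}$. The set $\Gamma Y\subset Z_a\cap\Omega$ is irreducible and constructible. The map $r$ sends it onto $Y$, with fibre $\Gamma y$ over $y$. By (2),
$$\dim\Gamma Y=\langle\nu+b-a,\rho_M\rangle+N(b)-N(a).$$

If $c$ is $L$-dominant with dominant conjugate $\bar c$, then
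$$\langle\bar c,\rho_H\rangle=\tfrac12\sum_{\beta>0}|\langle c,\beta\rangle|=\langle c,\rho_H\rangle+N(c).$$
Also $\nu+b-a$ lies in the coroot lattice of $M$, on which $\rho_H$ and $\rho_M$ agree. Hence $\dim\Gamma Y=\langle\nu+\mu-\lambda,\rho_H\rangle$. So the closure $C_Y$ of $\Gamma Y$ in $Z_a$ is a top component.

By continuity of $r$, the closure of $r(C_Y\cap\Omega)$ in $\mathrm{Gr}_M^\nu$ is $\overline Y$. The sets $Z_{a,b}$ for different $b$ are disjoint and locally closed. Thus $C_Y$ determines both $b$ and $Y$. This proves the theorem for $\mathcal A=\{a\}$.

### Step 4: different $a$

Choose $g_a\in H$ with $g_at^ao=t^\lambda o$. All the $g_aC_Y$ are top components of the same variety $\{y\in\mathrm{Gr}^\nu:d(y,t^\lambda o)=\mu\}$. We show that different $a$ give different components.

Consider the usual projection $\pi(gt^\nu o)=g(0)t^\nu o$ of $\mathrm{Gr}^\nu$ onto the flag variety $Ht^\nu o$, and the same map for $\lambda$. Let $(y,x)\in\mathrm{Gr}^\nu\times\mathrm{Gr}^\lambda$. By the Bruhat decomposition, $(\pi(y),\pi(x))$ is $H$-conjugate to $(t^\nu o,t^co)$ for some $c\in W\lambda$. The orbit $\iota(y,x)=W_\nu c$ is uniquely determined, and $\iota$ is $H(O)$-invariant.

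For $y\in\mathrm{Gr}^\nu_M$, the Bruhat decomposition in $M$ gives $\iota(y,t^ao)\subset W_\nu W_La$. By invariance, $\iota(y,t^\lambda o)\subset W_\nu W_La$ for all $y\in g_a\Gamma Y$. This set contains a dense open subset of $g_aC_Y$. The hypothesis on $\mathcal A$ therefore separates the components. ∎

**Proof of Corollary B.** Replacing $a,b$ by $L$-dominant conjugates under $W_L$, Theorem A gives
$$[V(\nu)\otimes V(b):V(a)]\ge[V_L(\nu)\otimes V_L(b):V_L(a)]\tag{3}$$
for dominant $\nu$ and arbitrary $a,b$. Part 2 follows because $V(b)^*=V(-b)$ and $V_L(b)^*=V_L(-b)$.

For part 1, let $\mathfrak n$ be the nilradical of the standard parabolic subalgebra with Levi factor $\mathrm{Lie}\,L$. For dominant $\nu$ we have $V(\nu)^{\mathfrak n}=V_L(\nu)$. Hence $E_L\subset E^{\mathfrak n}=\bigoplus_\nu V_L(\nu)^{\oplus[E:V(\nu)]}$. Now sum (3) over $\nu$ with these multiplicities. ∎

## 3. Two families of Littlewood–Richardson triples

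We say that a triple $(X,Y;\lambda)$ *occurs* if $V(\lambda)\subset V(X)\otimes V(Y)$. We use the following notation:

* $[j]=\{1,\dots,j\}$, $X_I=\sum_{i\in I}X_i$, and $|X|$ is the sum of all entries of $X$.
* $\mathbf 1=(1,\dots,1)$, and $\varepsilon_k$ is the $k$-th unit vector.
* $\varpi_k=(1^k,0,\dots,0)$ and $\varpi'_k=(0,\dots,0,1^k)$. If $k$ exceeds the length of the vector, $\varpi_k=\mathbf 1$.

For $I=\{i_1<\dots<i_r\}\subset[u]$ put $\tau(I)=(i_r-r,\dots,i_1-1)$. A *Horn triple* is a triple $(I,J,K)$ of $r$-subsets of $[u]$, with $0<r<u$, such that $(\tau(I),\tau(J);\tau(K))$ occurs for $\mathfrak{gl}_r$.

By the theorems of Klyachko [Kl] and Knutson–Tao [KT] (see [Fu]), the following are equivalent for dominant integral weights of $\mathfrak{gl}_u$:

* $(X,Y;\lambda)$ occurs.
* There are Hermitian matrices with spectra $X$ and $Y$ whose sum has spectrum $\lambda$.
* $|\lambda|=|X|+|Y|$, and $\lambda_K\le X_I+Y_J$ for all Horn triples.

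Twisting by multiples of the trace extends this to half-integral $X,Y$.

**Lemma 1.** *Let $\gamma,\eta\in\mathbb Z^u$. Suppose that all the inequalities $\gamma_{i+1}-\gamma_i\le1$ and $\eta_i-\eta_{i+1}\ge1$ hold, except that one of them may fail by exactly $1$. If $\gamma_{[j]}\le\eta_{[j]}$ for all $j$, then $\gamma_K\le\eta_{[\#K]}$ for all $K\subset[u]$.*

*Proof.* Put $f(K)=\eta_{[\#K]}-\gamma_K$. It suffices to show that some initial segment, possibly empty, minimizes $f$.

Let $K$ be a minimizer of size $r$ with an *ascent* $i$, meaning $i\notin K$ and $i+1\in K$. The integers
$$D^-=f(K\setminus\{i+1\})-f(K),\qquad D^+=f(K\cup\{i\})-f(K)$$
are nonnegative, and
$$D^-+D^+=(\gamma_{i+1}-\gamma_i)-(\eta_r-\eta_{r+1}).$$
Call the ascent *exceptional* if one of these two brackets is the one in the failing inequality. Then $D^-+D^+\le1$ always, and $D^-=D^+=0$ at a non-exceptional ascent.

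Take a minimizer $K$ of least size. If it has no ascent, it is an initial segment. Otherwise, at an ascent $i$ we have $D^->0$, so $i$ is exceptional and $D^+=0$. Take a largest minimizer $K'$ containing $K\cup\{i\}$. It has no exceptional ascent, since it contains $i$ and is larger than $K$. It has no other ascent, by maximality. So $K'$ is an initial segment. ∎

The next proof uses Horn inequalities in the manner of [CKM].

**Lemma 2.** *Let $\delta\in(\frac12\mathbb Z)^u$ satisfy $\delta_i-\delta_{i+1}=1$ for all $i$. Let $\lambda\in\mathbb Z^u$ be weakly decreasing, and put $h_j=2\delta_{[j]}-\lambda_{[j]}$.*

*(a) Write $h_u=qu+k$ with $0\le k<u$. Suppose that*
$$h_j\ge qj+\max(0,j+k-u)\qquad(1\le j\le u).$$
*Then $(\delta-s\mathbf 1-\varpi'_l,\ \delta-s\mathbf 1-\varpi'_{l'};\lambda)$ occurs for all integers $s$ and $0\le l,l'\le u$ with $2su+l+l'=h_u$.*

*(b) Suppose that $h_u=2t$ for an integer $0\le t<u$, and that $h_j\ge\min(2j,2t)$ for all $j$. Then $(\delta-\varpi_t,\delta-\varpi_t;\lambda)$ occurs.*

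*Proof.* After a shift we may assume that $\delta$ is integral. The trace conditions hold. Let $(I,J,K)$ be a Horn triple of $r$-subsets. Since $\delta_I=\delta_{[r]}-|\tau(I)|$ and $|\tau(I)|+|\tau(J)|=|\tau(K)|$,
$$\delta_I+\delta_J=\delta_{[r]}+\delta_K.\tag{4}$$

(a) Put $\alpha=-s\mathbf 1-\varpi'_l$, $\beta=-s\mathbf 1-\varpi'_{l'}$ and $\xi=-q\mathbf 1-\varpi'_k$. By Pieri's rule $(\alpha,\beta;\xi)$ occurs, so $\xi_K\le\alpha_I+\beta_J$. Lemma 1 applies to $\gamma=\lambda-\delta-\xi$ and $\eta=\delta$. With (4) it gives
$$\lambda_K\le\delta_{[r]}+\delta_K+\xi_K\le(\delta+\alpha)_I+(\delta+\beta)_J.$$

(b) Put $p=\#(I\cap[t])$, $p'=\#(J\cap[t])$, $m=\min(r,2t)$ and $w=2t-m$. We claim that
$$p+p'\le m+\#(K\cap[w]).\tag{5}$$
This is clear if $r\ge2t$ or $p+p'\le r$. Otherwise use Weyl's inequality $\tau(K)_{x+y-1}\le\tau(I)_x+\tau(J)_y$ with $x=r+1-p$ and $y=r+1-p'$. It gives
$$k_{p+p'-r}\le i_p+j_{p'}-r\le2t-r=w,$$
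which proves (5).

Since $\min(j,w)+\min(j,m)\le\min(2j,2t)\le h_j$, Lemma 1 applies to $\gamma=\lambda+\varpi_w-\delta$ and $\eta=\delta-\varpi_m$. With (4) and (5) it gives
$$\lambda_K\le\delta_{[r]}+\delta_K-m-\#(K\cap[w])\le\delta_I+\delta_J-p-p'.$$
This is the required Horn inequality. ∎

## 4. Proof of Theorem C

The "only if" direction is clear. For the converse we treat three settings together, indexed by $e$:

| $e$ | $\mathfrak g_n$ | $\varrho=\varrho^n=(n-1+e,\dots,1+e,e)$ |
|---|---|---|
| $1$ | $\mathfrak{sp}_{2n}$ | $\rho$ |
| $\frac12$ | $\mathfrak{so}_{2n+1}$ | $\rho$ |
| $0$ | $\mathfrak{so}_{2n+1}$ | $\rho-\frac12\mathbf 1$ |

We use the standard coordinates, in which $W$ acts by signed permutations. For a partition $\lambda=(\lambda_1,\dots,\lambda_n)$, with $\lambda_{n+1}=0$, put
$$z_i=2\varrho_i-\lambda_i,\qquad h_j=z_1+\dots+z_j .$$
Call $\lambda$ *bounded* if all $h_j\ge0$. Call it *admissible* if it is bounded and, when $e\ne\frac12$, $h_n$ is even. For $e\ne\frac12$, $h_n$ has the parity of $|\lambda|$.

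For $e=1$ and $e=\frac12$, the admissible partitions are exactly the dominant weights $\lambda\le2\rho$. So Theorem C follows from the next statement.

**Proposition 3.** *In each setting, $(\varrho,\varrho;\lambda)$ occurs for every admissible $\lambda$.*

### 4.1 Tools

Sums of occurring triples occur, as one sees by multiplying invariant sections on a product of three flag varieties. By the PRV theorem, the following triples occur for $1\le k\le n$:
$$(\varpi_k,\varpi_k;0),\qquad(\varpi_k,\varpi_k;2\varpi_1),\qquad(\varpi_{k-1},\varpi_k;\varpi_1).\tag{6}$$
For $\mathfrak{so}_{2n+1}$, so does $(\frac12\mathbf 1,\frac12\mathbf 1;\varpi_k)$ for $0\le k\le n$.

A partition with first part $m$ is a sum of $m$ vectors $\varpi_k$ with $k\ge1$. This gives the first tool.

**(Columns)** If $(\kappa,\kappa;\lambda)$ occurs and $\kappa'-\kappa$ is a partition, then $(\kappa',\kappa';\lambda+2j\varpi_1)$ occurs for all integers $0\le j\le\kappa'_1-\kappa_1$.

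Let $X\sqcup A$ denote the decreasing rearrangement of the absolute values of the entries of $X$ and $A$. The second tool is Corollary B(2) for the Levi subalgebra $\mathfrak{gl}_p\oplus\mathfrak g_{n-p}$.

**(Gluing)** Let $\lambda$ be a partition, and let $X,Y,A,B$ have entries in $e+\mathbb Z$. Suppose that $(X,Y;(\lambda_1,\dots,\lambda_p))$ occurs for $\mathfrak{gl}_p$ and $(A,B;(\lambda_{p+1},\dots,\lambda_n))$ occurs for $\mathfrak g_{n-p}$. Then $(X\sqcup A,Y\sqcup B;\lambda)$ occurs for $\mathfrak g_n$.

**Lemma 4.** *Assume Proposition 3 in rank $n\ge1$. Let $A-\varrho$ and $B-\varrho$ be partitions, with $B=A$ or $B=A+\varepsilon_k$. Let $\lambda$ be a partition such that:*

* *$\lambda_1>\lambda_2$, and $(\lambda_2,\dots,\lambda_n)$ is bounded in rank $n-1$;*
* *$\lambda_1\le A_1+B_1$, with strict inequality if $B=A+\varepsilon_k$ and $k>1$;*
* *$|A|+|B|-|\lambda|$ is even if $e\ne\frac12$.*

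*Then $(A,B;\lambda)$ occurs.*

*Proof.* If $B=A$, put $C=A$ and $\mu=\lambda$. Otherwise put $C=A-\varpi_{k-1}=B-\varpi_k$ and $\mu=\lambda-\varpi_1$. In both cases $C-\varrho$ and $\mu$ are partitions, $\mu_1\le2C_1$, and $|\mu|$ is even if $e\neq\frac12$. By (6) it suffices to show that $(C,C;\mu)$ occurs.

Let $j\ge0$ be the least integer with $\mu_1-2j\le2\varrho_1$. Then $j\le C_1-\varrho_1$. If $j>0$, then $\mu_1-2j\ge2\varrho_1-1$. For $n\ge2$ this exceeds $2\varrho_2\ge\mu_2$. For $n=1$ it gives $\mu_1-2j\ge0$, using parity when $e=0$. So $\mu-2j\varpi_1$ is an admissible partition. Apply Proposition 3 and (Columns). ∎

### 4.2 The inductive statement

Call a dominant weight $\kappa$ with entries in $e+\mathbb Z$ *thin* if $\varrho-\kappa$ is a partition. Equivalently, consecutive entries of $\kappa$ differ by at most $1$ and its last entry is at most $e$.

A *presentation* of $\lambda$ consists of:

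* a thin weight $\kappa$;
* an integer $0\le j\le\varrho_1-\kappa_1$ such that $\lambda^0=\lambda-2j\varpi_1$ is a partition;
* an index $1\le p\le n$ and occurring triples $(X,Y;(\lambda^0_1,\dots,\lambda^0_p))$ for $\mathfrak{gl}_p$ and $(A,B;(\lambda^0_{p+1},\dots,\lambda^0_n))$ for $\mathfrak g_{n-p}$, with $X\sqcup A=Y\sqcup B=\kappa$.

If $\lambda$ has a presentation, then $(\varrho,\varrho;\lambda)$ occurs, by (Gluing) and (Columns).

**Claim.** *Let $n\ge1$, and let $\lambda$ be admissible and satisfy*
$$h_n\text{ is even, or }h_i<i\text{ for some }i.\tag{P}$$
*Then $\lambda$ has a presentation.*

The Claim in rank $n$ implies Proposition 3 in rank $n$. For $e\ne\frac12$ this is immediate, and we treat those two settings first.

For $e=\frac12$, the remaining partitions have $h_i\ge i$ for all $i$, so they are bounded in the setting $e=0$. Put $k=0$ if $|\lambda|$ is even, and otherwise let $k$ be an odd column length of $\lambda$. Then $\lambda-\varpi_k$ is admissible for $e=0$. Add $(\frac12\mathbf 1,\frac12\mathbf 1;\varpi_k)$ to the triple given by Proposition 3 in that setting.

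### 4.3 Proof of the Claim

We use induction on $n$, assuming the Claim and Proposition 3 in smaller rank. Proposition 3 is trivial in rank $0$.

Call $i$ a *cut* if $h_m\ge h_i$ for all $m>i$. This says exactly that $(\lambda_{i+1},\dots,\lambda_n)$ is bounded in rank $n-i$. If $h_i$ is also even, this tail is admissible.

**Case 1: $1$ is a cut and $h_1$ is even.** Take $j=0$, $p=1$, $X=Y=(\lambda_1/2)$ and $A=B=\varrho^{n-1}$. The second triple occurs by induction. Since $\lambda_1/2\in e+\mathbb Z$ and $0\le\lambda_1/2\le\varrho_1$, the weight $X\sqcup A$ is thin.

This covers $n=1$, by (P), and it covers $h_1=0$. From now on $n\ge2$ and $h_1\ge1$.

**Case 2: $1$ and $2$ are cuts, $h_1$ is odd and $h_2$ is even.** Then $z_1,z_2$ are odd and positive. Put $j=1$ if $z_1=1$, and $j=0$ otherwise. Put
$$x=\tfrac12(\lambda_1+1)-j,\qquad y=\tfrac12(\lambda_2-1).$$
These lie in $e+\mathbb Z$ and satisfy $-\frac12\le y<x\le\varrho_2$.

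Take $p=2$, $X=Y=(x,y)$ and $A=B=\varrho^{n-2}$. We have $(\lambda_1-2j,\lambda_2)=(2x-1,2y+1)$, so the first triple occurs by the Clebsch–Gordan rule. The second occurs by induction. The weight $\kappa=X\sqcup A$ is thin, and $\varrho_1-\kappa_1\ge1\ge j$.

Assume now that neither Case 1 nor Case 2 applies. Let $v$ be the least index at which $h$ attains its minimum on $\{2,\dots,n\}$. It is a cut.

If $v\ge3$, then $z_v<0$, and $z_{v+1}\ge0$ if $v<n$. Hence $\lambda_v>\lambda_{v+1}$. So the next two cases are exhaustive.

**Case 3: $v=2$ and $\lambda_2=\lambda_3$.** Put $c=\lambda_2$. We have $z_2=z_3+2\ge2$ if $n\ge3$, and $z_2=2e\ge0$ if $n=2$. So $1$ is a cut. As Cases 1 and 2 do not apply, $h_1$ and $h_2$ are odd. Thus $c/2\in e+\mathbb Z$ and $\lambda_1-c$ is odd.

If $c=0$, then $e\ne\frac12$ and $h_n\equiv h_1\pmod 2$, contradicting admissibility. So $c>0$ and $n\ge3$.

Put $\theta=1$ if $\lambda_1\ge c+2$, and $\theta=0$ if $\lambda_1=c+1$. In the latter case $h_1=z_2+1\ge3$. Consider the partition
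$$\bar\lambda=(\lambda_1-2\theta,\lambda_3,\dots,\lambda_n)$$
in rank $n-1$. Its numbers $\bar h_i$ are
$$\bar h_1=h_1-2+2\theta,\qquad \bar h_i=\bar h_1+h_{i+1}-h_2 .$$
They are positive and satisfy $\bar h_{n-1}\equiv h_n\pmod 2$ and $\bar h_i\le h_{i+1}-2$. So $\bar\lambda$ is admissible and satisfies (P).

By induction $\bar\lambda$ has a presentation $(\bar\kappa,\bar j,p,X,Y,A,B)$. Since $\bar\lambda^0$ is a partition and $(\bar\kappa,\bar\kappa;\bar\lambda^0)$ occurs,
$$c\le\bar\lambda^0_1\le2\bar\kappa_1.$$
Hence $\kappa=(c/2)\sqcup\bar\kappa$ is thin, and $\kappa_1=\bar\kappa_1$. As $\varrho^n_1=\varrho_1^{n-1}+1$, the integer $j=\bar j+\theta$ is at most $\varrho_1-\kappa_1$. The weight $\lambda-2j\varpi_1$ is $\bar\lambda^0$ with $c$ inserted in the second place.

Insert $c/2$ into $X$ and into $Y$, and $c$ into $(\bar\lambda^0_1,\dots,\bar\lambda^0_p)$. The new triple occurs for $\mathfrak{gl}_{p+1}$, as block diagonal Hermitian matrices show. Keeping $A$ and $B$, we obtain a presentation of $\lambda$.

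**Case 4: $\lambda_v>\lambda_{v+1}$.** Put $u=v-1$ and $\delta=(\varrho_1,\dots,\varrho_u)$.

*Estimates for $u\ge2$.* Since $\lambda$ is weakly decreasing,
$$z_i\le z_m+2(m-i)\qquad(i\le m).\tag{7}$$
Let $2\le i\le u$, and put $S=h_u-h_i$ and $d=v-i$. By (7), $S\le(d-1)(z_v+d)$. Since $h_v<h_i$, we have $z_v\le-S-1$. Together these give $dS\le(d-1)^2$. Therefore
$$h_i\ge h_u-(u-i)\qquad(2\le i\le u).\tag{8}$$
Also by (7), $0>h_v-h_2\ge(u-1)(z_2-u)$. Hence $z_2\le u-1$ and $h_1=z_1\le u+1$. With (8) for $i=2$, this gives
$$h_u\le h_1+2u-3\le3u-2,\qquad h_v<h_2\le2u.\tag{9}$$

*Lemma 2(a) applies to $(\lambda_1,\dots,\lambda_u)$.* This is trivial for $u=1$. For $u\ge2$ write $h_u=qu+k$ with $0\le k<u$. For $2\le i\le u$, boundedness and (8) give
$$h_i\ge\max(0,(q-1)u+k+i)\ge qi+\max(0,i+k-u).$$
For $i=1$ we need $h_1\ge q$. This holds because $h_1\ge1$ and (9) give $h_u\le h_1+2u-3<(h_1+1)u$.

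**Case 4a: $h_u\le2u(n-u)$.** Write $h_u=2su+l+l'$ with
$$0\le s\le n-v,\qquad 0\le l\le l'\le\min(l+1,u).$$
Put $X=\delta-s\mathbf 1-\varpi'_l$ and $Y=\delta-s\mathbf 1-\varpi'_{l'}$. By Lemma 2(a), $(X,Y;(\lambda_1,\dots,\lambda_u))$ occurs.

Both $X$ and $Y$ are subsequences of $\varrho$. The complement of $X$ is
$$A=(\varrho_1,\dots,\varrho_s,\ \varrho_{s+v-l},\ \varrho_{s+v+1},\dots,\varrho_n).$$
The complement $B$ of $Y$ is given by the same formula with $l'$. So $B=A$ or $B=A+\varepsilon_{s+1}$, and both $A-\varrho^{n-u}$ and $B-\varrho^{n-u}$ are partitions.

We check the hypotheses of Lemma 4 for $(A,B;(\lambda_v,\dots,\lambda_n))$ in rank $n-u$.

* We have $\lambda_v>\lambda_{v+1}$, and $v$ is a cut.
* If $s\ge1$, then $A_1+B_1=2\varrho_1>\lambda_1\ge\lambda_v$. If $s=0$, then $A_1+B_1=2\varrho_v+h_u=\lambda_v+h_v\ge\lambda_v$.
* We have $|A|+|B|-(\lambda_v+\dots+\lambda_n)=h_n$, which is even if $e\ne\frac12$.

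So this triple occurs. We obtain a presentation with $\kappa=\varrho$, $j=0$ and $p=u$.

**Case 4b: $h_u>2u(n-u)$.** If $u=1$, this says $\lambda_1<2e$. Since $\lambda_1\ge\lambda_2>\lambda_3\ge0$, it forces $e=1$ and $\lambda=(1,1,0,\dots,0)$, which belongs to Case 2. So $u\ge2$. Then (9) forces $n=u+1=v$ and $h_u>2u$.

By (8), $h_i>2i$ for $2\le i\le u$. By (9), $h_1\ge4$. By (7), $h_u\le u(z_n+u+1)$, so $z_n>1-u$ and $h_n=h_u+z_n>n$.

Thus $h_i\ge i$ for all $i$, and (P) shows that $h_n=2t$ is even. By (9), $t<u$. Lemma 2(b), applied in size $n$, shows that $(\varrho-\varpi_t,\varrho-\varpi_t;\lambda)$ occurs for $\mathfrak{gl}_n$. This is a presentation with $\kappa=\varrho-\varpi_t$, $j=0$ and $p=n$.

This proves the Claim, Proposition 3 and Theorem C. ∎
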